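\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Cl}{Cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lemma}[theorem]{Lemma}
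\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Length sets and arithmetic hyperbolic lattices]{Growth of the length set characterizes arithmetic nonuniform hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\ge4$, a cusped hyperbolic $n$-orbifold of finite volume is arithmetic if and only if it has $O(e^{(n-1)L/2})$ distinct closed geodesic lengths up to $L$. This is Schmutz's conjecture for nonuniform lattices in higher dimensions. If the orbifold is not quasi-arithmetic, the growth exponent exceeds $(n-1)/2$ by at least $1/9$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $\Gamma$ be a lattice in $\Isom(\HH^n)$. The \emph{length set} of $\Gamma$ is the set of translation lengths $\ell(\gamma)$ of its loxodromic elements, taken without multiplicities. Put
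$$\cN_\Gamma(L)=\#\{\ell(\gamma):\gamma\in\Gamma,\ 0<\ell(\gamma)\le L\}.$$
The number of closed geodesics of length at most $L$ has order $e^{(n-1)L}/L$. We say that the length set has \emph{square-root growth} if
$$\cN_\Gamma(L)=O(e^{(n-1)L/2}).$$

For a Fuchsian group $|\tr\gamma|=2\cosh(\ell(\gamma)/2)$, so square-root growth means that the trace set has linear growth. Luo and Sarnak \cite{LS} proved that an arithmetic Fuchsian group has boundedly many traces in each unit interval. Sarnak \cite{Sar} conjectured that this \emph{bounded clustering} characterizes arithmeticity, and Schmutz proposed that the growth rate already does.

\begin{conjecture}[Schmutz \cite{Sch}]\label{conj}
A cofinite Fuchsian group whose length set has square-root growth is arithmetic.
\end{conjecture}

For nonuniform lattices, Sarnak's conjecture was proved by Geninska and Leuzinger \cite{GL} and extended to Kleinian groups by Hao \cite{H1}, who later proved Conjecture~\ref{conj} for nonuniform Fuchsian groups \cite{H2}. Bogachev \cite{Bog} recently showed that a Fuchsian or Kleinian lattice with uniformly separated traces is derived from a quaternion algebra. He also reports proposed solutions, obtained with Kolpakov, of the conjectures of Sarnak and Schmutz, and he notes that his argument does not immediately extend to $n>3$. On the arithmetic side, Marklof \cite{Mar} counted distinct lengths for $n=3$. In higher dimensions, exponential growth of mean multiplicities has been obtained by counting Salem numbers \cite{BLMT,Gre,CMRT}. We know of no converse for the length set when $n\ge4$.

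In this paper we prove the analogue of Conjecture~\ref{conj} for nonuniform lattices in all these dimensions. View $\Isom(\HH^n)$ inside $\mathrm O(n,1)$. Let $\Gamma^{(2)}$ be the subgroup generated by squares, and let $k$ be the field generated by its traces. A nonuniform lattice is \emph{quasi-arithmetic}, in the sense of Vinberg \cite{Vin}, if $k=\Q$. Arithmetic nonuniform lattices are quasi-arithmetic.

\begin{mthm}\label{main}
Let $n\ge4$ and let $\Gamma$ be a nonuniform lattice in $\Isom(\HH^n)$. Then $\Gamma$ is arithmetic if and only if its length set has square-root growth. More precisely:
\begin{enumerate}
\item If $\Gamma$ is arithmetic, then for every $\eps>0$ and all large $L$,
$$e^{(\frac{n-1}2-\eps)L}\le \cN_\Gamma(L)\ll e^{\frac{n-1}2L}.$$
\item If $\Gamma$ is not quasi-arithmetic, then $\cN_\Gamma(L)\ge e^{(\frac{n-1}2+\frac19)L}$ for all large $L$.
\item If $\Gamma$ is quasi-arithmetic but not arithmetic, then there is $\kappa>0$ such that $\cN_\Gamma(L)\ge L^\kappa e^{\frac{n-1}2L}$ for arbitrarily large $L$.
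\end{enumerate}
\end{mthm}

Both non-arithmetic cases occur in every dimension; see \cite{GPS,Tho}. The gap in (2) depends neither on $\Gamma$ nor on $n$. We do not obtain an exponential gain in (3), and the method does not apply to cocompact lattices.

As in \cite{H1}, we multiply a short element $\gamma$ by long unipotent elements $u(v)$, $v\in\Z^{n-1}$. In higher dimensions a length corresponds to a whole characteristic polynomial, and not to a trace. One family $\gamma u(v)$ already has almost square-root growth. The problem is to show that different families overlap less than they would in an arithmetic group.

When $k\ne\Q$, the characteristic polynomials of a family lie, together with their Galois conjugates, on a proper subvariety, and we count integer points to separate the families. When $k=\Q$ there is no such subvariety. A family is then a set of norms from a CM field that is restricted by a class group, and non-arithmeticity makes this class group larger than in the arithmetic case. We choose the size of $v$ so that the restriction can be detected from small prime factors. This choice is suggested by the threshold $(\log N)^{\log2}$ that Green and Soundararajan \cite{GS} found for the forms $x^2+dy^2$; see also Bourgain and Fuchs \cite{BF}.

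Section 2 contains the preliminaries, and Section 3 treats arithmetic lattices. Section 4 constructs the elements $\gamma$ used in both non-arithmetic cases. Parts (2) and (3) are proved in Sections 5 and 6. Section 7 gives a corollary.

\section{Definitions, notations, and preliminaries}

Throughout, $n\ge4$, $\Gamma$ is a nonuniform lattice, and
$$d=n-1,\qquad r=\lfloor (n+1)/2\rfloor .$$

\subsection{Coordinates at a cusp}
Let $U\cong\Z^d$ be the group of unipotent elements of $\Gamma^{(2)}$ fixing a given cusp. Let $\Gamma_u\subset\Gamma^{(2)}$ be generated by the $\Gamma$-conjugates of $U$. It is Zariski dense in $\mathrm{SO}(n,1)$, so its span over its trace field is a central simple algebra. This algebra is split, since it contains the rank one matrices $(u-1)^2$, $1\ne u\in U$. Thus, in a suitable basis and after scaling the form, $\Gamma_u$ and the form are defined over this field. Since $\Gamma$ normalizes the algebra, every $\gamma\in\Gamma$ is $\lambda$ times a matrix over the field, where $\lambda^2$ lies in the field. Hence the field is $k$. It is a number field by local rigidity \cite{GR}.

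We therefore have $\Gamma^{(2)}\subset G(k)$, where $G$ is the special orthogonal group of $k^{n+1}=ke\oplus V\oplus kf$ with the form
$$\langle ae+v+bf,\ a'e+v'+b'f\rangle=(v,v')-ab'-a'b .$$
Here $(\cdot,\cdot)$ is positive definite on $V\otimes\R$. For $z\in V$ define
$$u(z):\quad e\mapsto e,\qquad v\mapsto v+(v,z)e,\qquad f\mapsto f+z+\tfrac12(z,z)e.$$
We identify $V$ with $k^d$ so that $U=u(\Z^d)$.

If $k=\Q$ and $\Gamma^{(2)}$ is bounded in every $G(\Q_p)$, then $\Gamma^{(2)}$ preserves a lattice in $\Q^{n+1}$, and $\Gamma$ is arithmetic. Conversely, a nonuniform arithmetic lattice is commensurable with the integral orthogonal group of a rational form (see \cite{LM}). In that case $k=\Q$ and all eigenvalues are algebraic integers.

Let $\cO$ be the ring of integers of $k$. Let $S$ be a finite set of places, containing those above $2\infty$, outside which the form is unimodular and $\Gamma^{(2)}$ is integral. We enlarge $S$ finitely many times, depending only on $\Gamma$. Write $\|\cdot\|_w$ for the maximum norm at a place $w$, and $\|\cdot\|$ for the norm at the given real place. For $\gamma\in\Gamma^{(2)}$ and $w\in S$,
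\begin{equation}\label{height}
\|\gamma\|_w\ll\|\gamma\|^{O(1)} .
\end{equation}
Indeed, follow the geodesic from a base point $o$ to $\gamma o$. Its thick part contributes $O(1+\log\|\gamma\|)$ generators to a factorization of $\gamma$. A cusp excursion of length $t$ contributes a unipotent element, from one of finitely many cusp groups, whose norm is $O(e^t)$ at every place.

\subsection{A normal form}
For $g\in G$ put
$$c(g)=-\langle ge,e\rangle,\qquad \chi_g(t)=\det(t-g),\qquad P_g(t)=-\langle\adj(t-g)e,e\rangle .$$
Define the monic polynomial $\psi_g$ of degree $r$ by $\chi_g(t)=t^r\psi_g(t+t^{-1})$ for odd $n$, and by $\chi_g(t)=(t-1)t^r\psi_g(t+t^{-1})$ for even $n$.

Suppose $c=c(g)\ne0$. Then $ge=c\,u(a)f$ for a unique $a\in V$, and $g$ has a unique expression
$$g=u(a)\,\iota(c,m)\,u(z)\,u(-a),\qquad \iota(c,m):\ e\mapsto cf,\ \ f\mapsto c^{-1}e,\ \ v\mapsto mv,$$
with $m\in\mathrm O(V)$ and $\det m=-1$. Note that $g^{-1}e=c\,u(a-z)f$. We call $(a,c,m,z)$ the \emph{data} of $g$. The data of $gu(v)$ are $(a,c,m,z+v)$. For $\varphi\in\mathrm O(V)$, the conjugate of $g$ by $u(b)\varphi$ has data $(b+\varphi a,c,\varphi m\varphi^{-1},\varphi z)$.

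Put $\mu=m+m^{-1}$ and $s=t+t^{-1}$. The Schur complement of the block $t-m$ in $t-\iota(c,m)u(z)$ is
$$\begin{pmatrix}t&-1/c\\-c&\ t-\frac c2\bigl(z,(t+m)(t-m)^{-1}z\bigr)\end{pmatrix}.$$
The symmetric part of $(t+m)(t-m)^{-1}$ is $(t-t^{-1})(s-\mu)^{-1}$. Hence
\begin{equation}\label{chi}
\chi_g(t)=(t^2-1)\det(t-m)\Bigl[1-\frac c2\bigl(z,(s-\mu)^{-1}z\bigr)\Bigr],\qquad P_g(t)=c\det(t-m).
\end{equation}

Assume that $m$ has distinct eigenvalues. The minimal polynomial of $\mu$ is then $\pi=(s+2)\pi_0$ for odd $d$, and $\pi=(s^2-4)\pi_0$ for even $d$, with $\deg\pi_0=d-r\ge1$. We call $\pi_0$ the \emph{label} of $g$. Formula \eqref{chi} becomes
\begin{equation}\label{psi}
\psi_g(s)=\pi(s)\Bigl[1-\frac c2\bigl(z,(s-\mu)^{-1}z\bigr)\Bigr].
\end{equation}
If $g\in\Gamma^{(2)}$ and $c(z,z)>8$, then $\psi_g$ has a root larger than $2$ within distance $2$ of $c(z,z)/2$. So $g$ is loxodromic, and this root is $2\cosh\ell(g)$.

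\begin{lemma}\label{coset}
There are a normal subgroup $\Gamma_0\subset\Gamma^{(2)}$ of finite index in $\Gamma$ and a coset $\cC\subset\Gamma^{(2)}$ of $\Gamma_0$ such that, for every $g\in\cC$, we have $c\neq0$, the eigenvalues of $m$ are distinct, and $\psi_g$ and $\pi_0$ are irreducible over $k$.
\end{lemma}

\begin{proof}
Take degree one primes $\fp_1,\fp_2$ of $k$ above distinct large primes $p_1,p_2$. Two opposite unipotent radicals generate the spinor kernel $\Omega(\F_p)\subset G(\F_p)$. Hence $U$ and one conjugate generate $\Omega(\F_{p_1})\times\Omega(\F_{p_2})$ modulo $\fp_1\fp_2$.

A nondegenerate quadratic space of dimension $2j$ over $\F_p$ has a cyclic maximal torus of order $p^j\pm1$. For large $p$, the square of a generator has distinct eigenvalues $\lambda$, and $\lambda+\lambda^{-1}$ has degree $j$ over $\F_p$. With $j=r$ we obtain an element of $\Omega(\F_{p_1})$ with irreducible $\psi$. With $j=d-r$, adding the eigenvalue $-1$ (and $1$ if $d$ is even), we obtain $m$ over $\F_{p_2}$ with distinct eigenvalues and irreducible $\pi_0$. For a suitable $c$ we have $\iota(c,m)\in\Omega(\F_{p_2})$. Any $g$ with these two reductions has the stated properties.
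\end{proof}

Replacing $U$ by a multiple and rescaling the basis of $V$, we assume $U\subset\Gamma_0$. Let $B_N=\Z^d\cap(N,2N]^d$. An irreducible monic polynomial is determined by one root. So if $\cG\subset\cC$ consists of elements with $1\ll c\ll C$ and $\|z\|\ll1$, then for large $N$
\begin{equation}\label{count}
\cN_\Gamma\bigl(\log(CN^2)+O(1)\bigr)\ \ge\ \#\{\chi_{\gamma u(v)}:\gamma\in\cG,\ v\in B_N\}.
\end{equation}

When $k=\Q$ and $g\in\cC$, write $V=V_0\oplus V_1$ orthogonally, with $V_1=\ker(m^2-1)$. Then $K=\Q[m|_{V_0}]$ is a CM field. Its real subfield is $K^+=\Q(\beta)$, where $\beta=\mu|_{V_0}$ is a root of $\pi_0$. Identify $V_0$ with $K$ by sending the first nonzero projection of a basis vector to $1$. The form on $V_0$ becomes $\mathrm{Tr}_{K/\Q}(\delta\zeta\bar\zeta')$ with $\delta\in K^+$. If $\zeta$ is the $V_0$-component of $z$, then \eqref{psi} gives
\begin{equation}\label{norm}
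\psi_g(\beta)=-c\,\pi'(\beta)\,\delta\,\zeta\bar\zeta .
\end{equation}

\subsection{Counting results}
We use the following two theorems.

\begin{theorem}[Pila \cite{Pil}]\label{pila}
An irreducible affine variety of dimension $j$ and degree $D$ has $O(N^{j-1+1/D+\eps})$ integer points of size at most $N$. The constant depends only on $\eps$, $D$ and the ambient dimension.
\end{theorem}

\begin{theorem}[Thorner--Zaman {\cite[Theorem 1.1]{TZ}}, with class field theory]\label{BT}
Let $K$ be a number field of bounded degree and discriminant $D_K$. Let $A$ be a quotient of its ray class group modulo an integer $q\ge2$. For $x\ge(q|D_K|)^{O(1)}$, each class of $A$ contains $O(x/(|A|\log x))$ primes of norm at most $x$ not dividing $q$.
\end{theorem}

We also use the divisor bound and the Brauer--Siegel theorem: in bounded degree, the residue of $\zeta_K$ at $1$ is $|D_K|^{o(1)}$.

For a tuple $F$ of polynomials or numbers over $\cO_S$, let $\cont(F)$ be the index in $\cO_S$ of the ideal generated by all the coefficients. Part (2) of the next lemma is a uniform version of Ekedahl's sieve \cite{Eke}.

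\begin{lemma}\label{poly}
Fix bounds for the degrees, the number of variables and the length of the tuples.
\begin{enumerate}
\item There is $\rho>0$ with the following property. If $F$ is integral at a prime $\fp\mid p$ and nonzero modulo $\fp$, then the proportion of $v\in B_N$ with $\fp^j\mid F(v)$ is $O(p^{-\lceil\rho j\rceil}+1/N)$.
\item Let $\eps,\eps'>0$, and let $Y$ be large in terms of them. Let $F$ be a tuple over $\cO_S$ with no common nonconstant factor and with coefficients of height at most $X$. Then $\cont(F(y))\ll_Y X^\eps\cont(F)$ for all but a proportion $\eps'$ of the points $y$ with coordinates in $\{1,\dots,Y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In one variable and degree at most $D$, interpolation shows that the ideal of values at $x_0,\dots,x_D$ contains $\prod_{i<l}(x_l-x_i)$ times the ideal of coefficients.

(1) In one variable, it follows that the solutions lie in at most $D$ classes modulo $p^{\lceil\rho j\rceil}$. In general, view $F$ as a polynomial in the last variable. Either all its coefficients have order at least $j/2$, or the value of its primitive part has order greater than $j/2$. Induction on the number of variables finishes the proof.

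(2) We use induction again, the case of no variables being trivial. Write $y=(y',i)$, and let $\mathfrak c$ be the ideal of coefficients of $F(y',\cdot)$. For most $y'$ it has index $O(X^{\eps/2}\cont F)$. By B\'ezout's identity over $k(y')$ and Cramer's rule, the ideal of $F$ contains a nonzero $R\in\cO_S[y']$ of bounded degree and height $O(X^{O(1)})$. For most $y'$ we have $R(y')\ne0$.

The ideals $\mathfrak d_i=(F(y',i))$ contain $R(y')$ and are divisible by $\mathfrak c$. At each prime, at most $D$ of them have larger order than $Y!^{D}\mathfrak c$. Hence $\prod_{i\le Y}(\mathfrak d_i/\mathfrak c)$ divides $Y!^{DY}R(y')^D$. So all but $\sqrt Y$ of the $\mathfrak d_i/\mathfrak c$ have index $O_Y(X^{O(1/\sqrt Y)})$.
\end{proof}

\section{Arithmetic lattices}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Here $k=\Q$. For the lower bound, fix $\gamma\in\cC$. By \eqref{psi} and \eqref{norm}, $\chi_{\gamma u(v)}$ determines $\zeta\bar\zeta$, and it determines up to sign the components of $z(\gamma)+v$ on the eigenlines in $V_1$. The element $\zeta$ lies in a fixed fractional ideal, and units of relative norm one are roots of unity. By the divisor bound, $v\mapsto\chi_{\gamma u(v)}$ is at most $N^{o(1)}$ to one on $B_N$. Now apply \eqref{count}.

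For the upper bound put $X=e^L$. Each $\gamma\in\Gamma$ is $\sqrt D$ times a rational matrix, with $D$ in a finite set of squarefree positive integers. Fix $D$ and $\det\gamma$. If $\ell(\gamma)\le L$, each coefficient of $\det(t-\gamma)$ is $O(X)$ and lies in $\Z$ or in $\sqrt D\,\Z$. So it takes $O(X)$ values.

If $n$ is odd and $\det\gamma=-1$, the characteristic polynomial is $t^2-1$ times a palindromic polynomial of degree $d$. This leaves $O(X^{d/2})$ possibilities.

In the other cases we may assume $\det\gamma=1$, replacing $\gamma$ by $-\gamma$ if $n$ is even. When $\det((1+\gamma)/2)$ is nonzero, it represents the spinor norm of $\gamma$ \cite{Zas}. The group $\pm\Gamma\cap G$ is finitely generated, so it has finitely many spinor norms over the field generated by its entries. Hence the numbers $\det(1+\gamma)$ are squares in one fixed number field. Therefore the nonzero ones lie in finitely many square classes of $\Q(\sqrt D)$.

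If $n$ is even, taking determinants shows that $D=1$. Then $\det(1+\gamma)$ takes $O(X^{1/2})$ values. Together with $r-1$ coefficients it determines $\psi_\gamma$, and $r-\frac12=\frac d2$.

If $n$ is odd, the pair $\det(1\pm\gamma)$ takes $O(X)$ values. This is clear for $D=1$. For $D>1$ the two numbers are conjugate. So, up to finitely many fixed factors, $\det(1+\gamma)$ is the square of an element of a fixed fractional ideal with both conjugates $O(X^{1/2})$. This pair and $r-2$ coefficients determine $\psi_\gamma$, and $r-1=\frac d2$.
\end{proof}

\section{Elements in general position}

From now on $\eps>0$ is small, and $C$ is large in terms of $\eps$. Multiplicative constants may depend on $\Gamma$ and $\eps$. Constants in exponents, as in $C^{O(1)}$ and $C^{O(\eps)}$, depend only on $\Gamma$.

\subsection{Prestep: three subvarieties of codimension two}
For $g\in G$ put
$$\Delta(g)=\det(e,ge,\dots,g^ne),\qquad J(g)=e\wedge(g-g^{-1})e\wedge\dots\wedge(g^r-g^{-r})e .$$
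Put $E(g)=\det(1+g)$ for even $n$, and $E(g)=\det(1-g^2)$ for odd $n$. By irreducibility of $\psi_g$, the function $E$ does not vanish on $\cC$. Let
$$W(g)=\{v\in V:\langle(g^i-g^{-i})e,v\rangle=0\text{ for }1\le i\le r\}.$$
The vectors $(g^i-g^{-i})e$ lie in $e^\perp$. So if $J(g)\ne0$, then $\dim W(g)=d-r<d/2$, and $J(g)$ is a Pl\"ucker vector of the orthogonal complement of $W(g)$ in $V$. The derivative of $\tr\,(gu(v))^i$ at $v=0$ is $v\mapsto i\langle(g^i-g^{-i})e,v\rangle$. Hence
\begin{equation}\label{kernel}
\text{the differential of $v\mapsto\chi_{gu(v)}$ at $0$ has kernel contained in }W(g).
\end{equation}

Define three tuples of regular functions on $G$. Let $F^1$ consist of the coefficients of $P_g$. Let $F^2$ consist of the coefficients of the polynomial $v\mapsto\disc\chi_{gu(v)}$. Let $F^3$ generate the ideal of functions $F$ with $FE\in(J)^2$, where $(J)$ is the ideal generated by the coordinates of $J$. We enlarge $S$ so that these functions and relations are defined over $\cO_S$.

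\begin{lemma}\label{codim}
The zero set of each tuple $F^1,F^2,F^3$ has codimension at least two.
\end{lemma}

\begin{proof}
We work over $\C$.

\textbf{The tuple $F^1$.} If $P_g=0$, then $\langle g^ie,e\rangle=0$ for all $i$. The hypersurface $c=0$ is irreducible, because $g\mapsto ge$ fibers it, with irreducible fibers, over the nonzero points of a quadric cone of rank $d\ge3$. By Witt's theorem it contains an element with $\langle ge,g^{-1}e\rangle\ne0$. So the zero set is a proper subset of it.

\textbf{The tuple $F^2$.} An irreducible divisor in the zero set is a component of $\{\disc\chi=0\}$, so it is invariant under conjugation. It is also invariant under right multiplication by $u(V)$, hence by all conjugates of $u(V)$. These generate $G$, a contradiction.

\textbf{The tuple $F^3$.} We show that $E\in(J)^2$ at the generic point of every irreducible divisor $Z$.

Suppose first that $Z$ meets the regular semisimple set. There $g$ can locally be diagonalized holomorphically, with eigenvalues $a_j^{\pm1}$ for $j\le r$, and also $1$ if $n$ is even. Let $H_j$ act by $\pm1$ on the eigenlines of $a_j^{\pm1}$ and by $0$ on the others. Then $J=\Theta\cdot e\wedge H_1e\wedge\dots\wedge H_re$, where
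\begin{equation}\label{weyl}
\Theta=\det(a_j^i-a_j^{-i})=\pm\prod_j(a_j-a_j^{-1})\prod_{i<j}(a_i+a_i^{-1}-a_j-a_j^{-1}).
\end{equation}
On the regular semisimple set, $\Theta^2$ is a unit times $E$. The wedge vanishes only if $e$ is an eigenvector of a nonzero combination of the $H_j$. Since $r\ge2$, this forces two of the components of $e$ on the $2r$ eigenlines to vanish. This has codimension two in the null cone, as the vanishing of one component defines an irreducible quadric of rank $d$. The claim follows for such $Z$.

Otherwise $Z$ is a component of the complement of the regular semisimple set, and is invariant under conjugation. By \cite{Ste}, irregular elements have codimension three and the fibers of the adjoint quotient have constant dimension. So a generic $g\in Z$ is regular, and its semisimple part is generic in the kernel of a root. Such a $g$ has two Jordan blocks of size two, or one of size three, and exactly one block for each eigenvalue. It therefore has a cyclic null vector. After conjugating $g$ we may assume that this vector is $e$.

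If $J(g)=0$, then $\chi_g$ divides a nonzero Laurent polynomial $b_0+\sum_{i\le r}b_i(t^i-t^{-i})$. For even $n$ the degree is too small. For odd $n$ this polynomial would be a multiple of the nonconstant symmetric polynomial $t^{-r}\chi_g$, which is impossible. Hence $(J)$ is the unit ideal at the generic point of $Z$.
\end{proof}

\subsection{Step one: moving an element into general position}
If $k\neq\Q$, fix an embedding $\sigma:k\to\C$ other than the given one. The closed subgroup of $G\times G^\sigma$ generated by the groups
$$\{(\gamma u(v)\gamma^{-1},\ (\gamma u\gamma^{-1})^\sigma(v)):v\in\C^d\},\qquad\gamma\in\Gamma,$$
is all of $G\times G^\sigma$. Otherwise its Lie algebra would be the graph of an isomorphism of simple Lie algebras that matches $u$ with $u^\sigma$. Such an isomorphism is induced by an isometry; for $n=7$, triality is excluded because it moves the conjugacy class of $u(V)$. Then $\sigma$ would fix the traces of $\Gamma_u$, which generate $k$.

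So there is a finite product $\theta(y)=\prod_i\gamma_iu(y_i)\gamma_i^{-1}$ such that $(\theta,\theta^\sigma)$ is dominant onto $G\times G^\sigma$. If $k=\Q$, we only ask that $\theta$ be dominant onto $G$. For integral $y$ we have $\theta(y)\in\Gamma_0$.

The next lemma corrects any element by a finite set, in the spirit of \cite{AMS}.

\begin{lemma}\label{general}
There is a finite set $\Sigma\subset\Gamma_0$, depending on $\eps$, such that for every $\gamma_0\in\cC$ some $\gamma\in\Sigma\gamma_0\Sigma$ has the following properties.
\begin{enumerate}[\rm(G1)]
\item For every $w\in S$,
$$|c(\gamma)|_w\gg\|\gamma\|_w,\qquad|\Delta(\gamma)|_w\gg\prod_{i=1}^n\|{\wedge^i}\gamma\|_w,\qquad\|J(\gamma)\|_w^2\gg|E(\gamma)|_w\|\gamma\|_w^d .$$
\item $\cont(F^i(\gamma))\ll\|\gamma\|^\eps$ for $i=1,2,3$.
\item If $k\ne\Q$, then $W(\gamma)$ and $W(\gamma)^\sigma$ have zero intersection in $\C^d$.
\end{enumerate}
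\end{lemma}

We say that such a $\gamma$ is \emph{in general position}.

\begin{proof}
Take $\gamma=\theta(y)\gamma_0\theta(y')$, where $(y,y')$ has coordinates in $\{1,\dots,Y\}$. We show that each property fails on an arbitrarily small proportion of this grid when $Y$ is large, uniformly in $\gamma_0$.

\textbf{(G1).} A nonzero polynomial of degree $D$ vanishes on a proportion at most $D/Y$ of the grid. So the maximum over any larger subset is a norm on such polynomials. Hence, off a proportion $D/Y$, the value of a polynomial is $\gg_Y$ its norm.

Let $F$ be a regular function on $G$. Let $F^*(g)$ be the maximum of $|\cdot|_w$ at $g$ over a basis of the span of the two-sided translates of $F$. Since $\theta$ is dominant, the norm of the polynomial $F(\theta(y)\gamma_0\theta(y'))$ is comparable to $F^*(\gamma_0)$.

Over a finite extension of $k_w$ splitting $G$, the Cartan decomposition writes $\gamma_0$ as a diagonal element $a$ multiplied on both sides by bounded elements. Let $\nu_1\ge\dots\ge\nu_r\ge1$ be the $r$ largest absolute values of the entries of $a$. Then $F^*(\gamma_0)\asymp F^*(a)$. Moreover $F^*(a)$ dominates every monomial occurring in $a\mapsto F(hah^{-1})$, for any fixed $h\in G$, because a translation invariant space of functions on a torus is spanned by characters.

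Take $h$ generic. For $c$, every $a_j^{\pm1}$ occurs. For $\Delta$ we get a nonzero multiple of the Vandermonde determinant of the eigenvalues, whose largest monomial has size $\prod_i\|{\wedge^i}a\|$. For $J$ we get a nonzero multiple of \eqref{weyl}, whose largest monomial has size $\prod_j\nu_j^{r+1-j}$. Finally, $|E(\gamma)|_w\ll\prod_j\nu_j^{2r-d}$, since $2r-d$ is $1$ for even $n$ and $2$ for odd $n$. The three inequalities follow.

\textbf{(G2).} The map $(y,y')\mapsto\gamma$ is a submersion unless both $y$ and $y'$ are critical for $\theta$. So it is a submersion outside codimension two. By Lemma~\ref{codim}, the polynomials in the tuple $F^i(\theta(y)\gamma_0\theta(y'))$ have no common nonconstant factor. Their coefficients are regular functions of $\gamma_0$ with no common zero. After enlarging $S$, independently of $\eps$, the Nullstellensatz shows that their content is $1$. Apply Lemma~\ref{poly}(2) and \eqref{height}.

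\textbf{(G3).} If $g$ is real and $J(g)\ne0$, then $W(g)$ is nondegenerate. So its translates by $\mathrm{SO}(V)(\C)$ are dense in the Grassmannian, and they are the spaces $W$ of conjugates of $g$. As $\dim W<d/2$, the intersection is zero on a nonempty open subset of $G\times G^\sigma$. Now use the dominance of $(\theta,\theta^\sigma)$.
\end{proof}

By (G1), the vectors $a$ and $z$ of an element in general position are bounded at every place of $S$. In particular, a double coset $U\gamma U$ contains $O(1)$ such elements. A \emph{$C$-family} is a set $\cG\subset\cC$ of elements in general position, of norm at most $C$, lying in distinct double cosets. Inequality \eqref{count} applies to it.

The coset $\cC$ has $\asymp C^d$ elements of norm at most $C$, by the usual lattice point count. So Lemma~\ref{general} gives a $C$-family with $\asymp C^d$ elements for every large $C$.

\subsection{Step two: elements with the same polynomials}
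If $\Delta(g)\ne0$, identify $k[t]/(\chi_g)$ with $k^{n+1}$ by $F\mapsto F(g)e$. Let $\cL(g)\subset k[t]/(\chi_g)$ be the lattice corresponding to $\cO^{n+1}$. Since
$$P_g/\chi_g=-\sum_{i\ge0}\langle g^ie,e\rangle t^{-i-1},$$
the form on $k[t]/(\chi_g)$ and the number $\Delta(g)^2$ depend only on $(\chi_g,P_g)$.

Suppose that $g,g'\in\cC$ have the same pair $(\chi,P)$, with $\Delta\neq0$. The map $h:F(g)e\mapsto F(g')e$ is an isometry that fixes $e$ and conjugates $g$ to $g'$. Therefore
\begin{equation}\label{conjugator}
h=u(a')\varphi u(-a),\qquad\varphi\in\mathrm O(V),\quad\varphi m\varphi^{-1}=m',\quad\varphi z=z' .
\end{equation}
It preserves $\cO_\fp^{n+1}$ exactly when $\cL(g)_\fp=\cL(g')_\fp$.

\begin{lemma}\label{rigid}
Let $\cG$ be a $C$-family and let $N\ge C$.
\begin{enumerate}
\item The elements of $\cG$ with a given label have at most $C^{O(\eps)}$ polynomials $P$.
\item For each $\gamma\in\cG$ one can declare $9/10$ of the pairs $(\gamma,v)$, $v\in B_N$, \emph{admissible}, so that the following holds. For an admissible pair, $g=\gamma u(v)$ has $\Delta(g)\ne0$. Given $(\chi,P)$ and a set $\Pi$ of primes, the admissible $g$ with these polynomials give at most
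$$C^{O(\eps)}\prod_{\fp\in\Pi\setminus S}(1+\ord_\fp\Delta(g))^{O(1)}$$
different tuples $(\cL(g)_\fp)_{\fp\in\Pi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) These polynomials are proportional, and each has content $O(C^\eps)$. So the ratio to a fixed one generates one of $C^{O(\eps)}$ fractional ideals of $\cO_S$. Each such ideal has $(\log C)^{O(1)}$ generators of height $C^{O(1)}$.

(2) Call a prime outside $S$ \emph{bad} if it divides $c\disc P$. By \eqref{height} there are $O(\log C/\log\log C)$ bad primes. Call $(\gamma,v)$ admissible if
\begin{itemize}
\item $|\Delta(g)|_\fp\gg|\Delta(\gamma)|_\fp$ at the finite places of $S$, and
\item the part of $\disc\chi_g$ supported on bad primes has norm at most $C^{2\eps}$.
\end{itemize}
With a small enough constant, the first condition holds for $95\%$ of the $v$, by Lemma~\ref{poly}(1). For the second, the polynomial $v\mapsto\disc\chi_{\gamma u(v)}$ has content $O(C^\eps)$. Its values on $B_N$ are nonzero and have height $N^{O(1)}$. By Lemma~\ref{poly}(1), each bad prime contributes on average $O(1)$ to the logarithm of the norm, beyond its contribution to the content. The total is $o(\log C)$, and Markov's inequality applies.

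Let $\fp\in S$. Write $\adj(t-g)e=\sum_{i=0}^n f_it^{n-i}$. As elements of $k[t]/(\chi)$, the $f_i$ depend only on $\chi$. We have $\|f_i\|_\fp\ll\|{\wedge^i}\gamma\|_\fp$ and $\det(f_0,\dots,f_n)=\Delta(g)$. By (G1) and admissibility, all these inequalities are equalities up to constants, and the normalized $f_i$ span a sublattice of bounded index in $\cO_\fp^{n+1}$. Thus $\cL(g)_\fp$ contains with bounded index a lattice $\bigoplus\fp^{j_i}f_i$, where $|j_i|\ll\log C$. This leaves $(\log C)^{O(1)}$ possibilities.

Let $\fp\notin S$, and put $A=\cO_\fp[t]/(\chi)$. The residue pairing on $A$ is perfect, so the dual of $A$ for our form is $P^{-1}A$. The lattice $\cL(g)_\fp$ is a self-dual $A$-module containing $A$. So it corresponds to an ideal of $\cO_\fp[t]/(\chi,P)$, a ring annihilated by $\Delta(g)^2$.

If $\fp$ is not bad, this ring is a quotient of the maximal order $\cO_\fp[t]/(P)$. It then has $(1+\ord_\fp\Delta(g))^{O(1)}$ ideals. If $\fp$ is bad, let $\tilde A$ be the maximal order containing $A$. An ideal $\mathfrak i\ni\Delta(g)^2$ of $A$ lies between $(\disc\chi)\mathfrak i\tilde A$ and $\mathfrak i\tilde A$. There are $(1+\ord_\fp\Delta(g))^{O(1)}$ choices for $\mathfrak i\tilde A$, and then $|\cO_\fp/(\disc\chi)|^{O(1)}$ choices for $\mathfrak i$. Multiplying over $\fp\in\Pi$ proves the lemma.
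\end{proof}

\section{Lattices that are not quasi-arithmetic}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Assume $k\ne\Q$. Take a $C$-family $\cG$ with $M\asymp C^d$ elements, and put $N=M^2$. Call $(\gamma,v)$ \emph{regular} if the polynomial map $v\mapsto(\chi_{\gamma u(v)},\chi^\sigma_{\gamma u(v)})$ has injective differential at $v$. This holds at $v=0$ by \eqref{kernel} and (G3), so it fails at $O(N^{d-1})$ points of $B_N$. Hence there are $\gg MN^d$ pairs that are both admissible and regular. We count \emph{collisions}
$$\chi_{\gamma u(v)}=\chi_{\gamma'u(v')}$$
between such pairs.

\textbf{Step 1.} Fix $\gamma$ and $\gamma'$. This equation and its conjugates define a $\Q$-subvariety of $\C^{2d}$ of bounded degree. At a collision, its tangent space projects injectively to each factor $\C^d$. So a component containing a collision has dimension at most $d$.

A component of smaller dimension has $O(N^{d-1})$ points in $B_N^2$. So does a component not defined over $\Q$, since its rational points also lie on a conjugate. A component of dimension $d$ and degree at least two has $O(N^{d-1/2+\eps})$ such points, by Theorem~\ref{pila}. Each remaining component is the graph of an affine bijection with linear part $\varphi\in\mathrm{GL}_d(\Q)$. Call the collisions on these graphs \emph{linear}.

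\textbf{Step 2.} We claim that a given $(\gamma,v)$ takes part in at most $C^{O(\eps)}$ linear collisions.

On such a graph the two polynomials \eqref{chi} agree identically. The only point where the differential of \eqref{chi} with respect to $z$ vanishes is $z=0$. So the affine map is $z'=\varphi z$. Comparing constant terms gives $\det(t-m)=\det(t-m')$. Expanding at $s=\infty$ then gives, for all $z$,
$$c(z,z)=c'(\varphi z,\varphi z),\qquad c(z,\mu z)=c'(\varphi z,\mu'\varphi z).$$
Thus $\varphi^{-1}m'\varphi$ is an isometry with the same symmetric part as $m$. There are at most $2^d$ such isometries, since the eigenspaces of $\mu$ have dimension at most two.

Sort the partners $g'=\gamma'u(v')$ according to $\varphi^{-1}m'\varphi$, $P_{g'}$ and $\cL(g')$. By Lemma~\ref{rigid} and the divisor bound, there are $C^{O(\eps)}$ classes. Let $g',g''$ lie in one class, with linear parts $\varphi',\varphi''$. Then $c'=c''$. So $\varphi_0=\varphi''\varphi'^{-1}$ is an isometry carrying $(m',z')$ to $(m'',z'')$, and $h=u(a'')\varphi_0u(-a')$ is the conjugator \eqref{conjugator}. In particular $h$ has entries in $\cO$.

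The matrix $\varphi_0$ is bounded at the given real place, where the form is definite. It is rational, so it is bounded at every archimedean place. So are $a'$ and $a''$. Hence there are $O(1)$ possibilities for $h$. Since $g''=hg'h^{-1}$ determines $(\gamma'',v'')$, the claim follows.

\textbf{Step 3.} The number of collisions is therefore
$$\ll M^2N^{d-1/2+\eps}+MN^dC^{O(\eps)}\ll MN^dC^{O(\eps)} .$$
By the Cauchy--Schwarz inequality, there are at least $MN^dC^{-O(\eps)}\gg C^{d+2d^2-O(\eps)}$ distinct characteristic polynomials. Apply \eqref{count} with $CN^2\asymp C^{1+4d}$. Since $d\ge3$,
$$\frac{d+2d^2}{1+4d}=\frac d2+\frac d{8d+2}>\frac d2+\frac19 .$$
As $\eps$ is arbitrary and every large $C$ is allowed, the proof is complete.
\end{proof}

\section{Quasi-arithmetic lattices}

In this section $k=\Q$ and $\Gamma$ is not arithmetic. So $\Gamma_0$ is unbounded at some prime $p_0\in S$.

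\subsection{Step one: the class numbers are large}

\begin{lemma}\label{family}
There is $\eta\in(0,\frac14)$, independent of $\eps$, such that for arbitrarily large $C$ there is a $C$-family $\cG$ with $|\cG|\ge C^{3d/4}$, all of whose elements satisfy $\|\gamma\|\ge C/2$ and $\|\gamma\|_{p_0}\ge C^\eta$.
\end{lemma}

\begin{proof}
The group $\Gamma_0$ spans the matrix algebra, so its traces are unbounded at $p_0$. Hence some element has an eigenvalue of $p_0$-adic absolute value greater than $1$. For large $X$, a power $b$ of this element has $\|b\|\le X^{1/10}$ and $\|b\|_{p_0}\ge X^{4\eta}$, for a fixed small $\eta$.

For each of the $\asymp X^d$ elements $\gamma_0\in\cC$ of norm at most $X$, one of $\gamma_0$ and $b\gamma_0$ has $p_0$-adic norm $\gg X^{2\eta}$. Apply Lemma~\ref{general} to it. Keep one element in each double coset, and then keep the most popular dyadic range $[C/2,C]$ of norms. There remain $\gg X^d/\log X$ elements, and $C\ll X^{11/10}$. By discreteness, $C\to\infty$ with $X$.
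\end{proof}

Let $\gamma\in\cG$ have data $(a,c,m,x)$, and let $K$ be its CM field. Its discriminant is at most $C^{O(1)}$. Let $T$ be the norm one torus of $K/K^+$, acting on $V_0=K$ by multiplication and trivially on $V_1$. Let $\mathbb A_f$ be the finite adeles of $\Q$, and put
$$\Cl_\gamma=T(\Q)\backslash T(\mathbb A_f)/\mathrm{Stab}(x+\hat\Z^d).$$

\begin{lemma}\label{class}
The map $b\mapsto b/\bar b$ on ideles makes $\Cl_\gamma$ a quotient of the ray class group of $K$ modulo an integer $q\le C^{O(1)}$. If $\eps$ is small, then
$$|\Cl_\gamma|\ge H:=C^{d/2+\eta}.$$
\end{lemma}

\begin{proof}
Let the algebra $K$ act by zero on $V_1$, and put
$$\mathfrak b=\{b\in K:\ b\text{ and }\bar b\text{ map }\Z^d+\Z x\text{ into }\Z^d\}.$$
This is a lattice closed under multiplication and conjugation. So $A=\Z+\mathfrak b$ is an order. By \eqref{height}, $\mathfrak b\supset q\cO_K$ for some $q\le C^{O(1)}$. The stabilizer consists of the $t\in T(\mathbb A_f)$ with $t-1\in\mathfrak b\otimes\hat\Z$. The first assertion now follows from Hilbert's Theorem 90.

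Write $A^\pm$ for the $\pm1$-eigenlattices of conjugation, and $A_p^1$ for the norm one elements of $A_p$. We first show that
\begin{equation}\label{cov}
|\Cl_\gamma|\ge C^{-o(1)}\covol(A^-).
\end{equation}
The class group of $T$ for the maximal compact subgroup maps onto $\{[\fa/\bar\fa]\}\subset\Cl(K)$. By the ambiguous class number formula, this image has order at least $C^{-o(1)}h_K/h_{K^+}$. The regulators of $K$ and $K^+$ have bounded ratio. So by Brauer--Siegel this is at least
$$C^{-o(1)}|D_K/D_{K^+}|^{1/2}\asymp C^{-o(1)}\covol(\cO_K^-).$$
Passing to our stabilizer multiplies the class number by $\gg\prod_{p\mid q}[\cO_{K,p}^1:A_p^1]$, since $K$ has boundedly many roots of unity.

The norms of units of $A_p$ contain the squares of units of $A_p^+$, so they have bounded index. The units of an order of bounded rank over $\Z_p$ occupy a proportion $\gg1$ of it. The same statements hold for $\cO_K$. Hence, with constants depending only on $n$,
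$$[\cO_{K,p}^1:A_p^1]\asymp\frac{[\cO_{K,p}^\times:A_p^\times]}{[(\cO_{K,p}^+)^\times:(A_p^+)^\times]}\asymp\frac{[\cO_{K,p}:A_p]}{[\cO_{K,p}^+:A_p^+]}\asymp[\cO_{K,p}^-:A_p^-].$$
Since $q$ has $o(\log C)$ prime factors, \eqref{cov} follows.

By \eqref{chi}, $\chi_{\gamma u(v)}$ is constant for $x+v\in T(\R)x$. So $K^-x\subset W(\gamma)$ by \eqref{kernel}. The $V_0$-component of $x$ is nonzero, by \eqref{norm} and the irreducibility of $\psi_\gamma$. Comparing dimensions gives $K^-x=W(\gamma)$. Now $2A^-\subset\mathfrak b$, so $2A^-x$ is a full sublattice of $W(\gamma)\cap\Z^d$. As $\|x\|\ll1$, and a rational subspace and its orthogonal complement have comparable heights,
$$\covol(A^-)\gg\covol(W(\gamma)\cap\Z^d)\asymp\prod_w\|J(\gamma)\|_w .$$
For $p\notin S$ we have $\|J(\gamma)\|_p^2\ge\|F^3(\gamma)\|_p|E(\gamma)|_p$. By (G2), the product formula and (G1),
$$\prod_w\|J(\gamma)\|_w^2\gg C^{-\eps}\prod_{w\in S}\frac{\|J(\gamma)\|_w^2}{|E(\gamma)|_w}\gg C^{-\eps}\prod_{w\in S}\|\gamma\|_w^d\gg C^{(1+\eta)d-\eps}.$$
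Since $d\ge3$, the lemma follows.
\end{proof}

\subsection{Step two: prime factors of a typical vector}
After shrinking $\cG$ by a factor $O(\log C)$, we may assume that it has $M$ labels, each carried by between $R$ and $2R$ elements. Then $MR\ge H$ and $M\ll C^d$. Choose $N$ so that
\begin{equation}\label{choice}
Q:=2^\Lambda\asymp\max(M,C^\eps),\qquad\text{where }\Lambda=\log\log N .
\end{equation}
In particular $N\ge C$ and $\log N\le C^{2d}$. Let $I$ be the set of primes in $(Y_0,Y_1]$, where $Y_0=C^B$ and $Y_1=N^{1/\Lambda^4}$.

By \eqref{height} we can fix $B$, depending only on $\Gamma$, so that every $p\in I$ is a prime of good reduction for all $\gamma\in\cG$. By this we mean the following. The data of $\gamma$ are $p$-integral. The numbers $c$, $\delta$, $q$ and $\disc\det(t-m)$ are units at $p$, and so is the resultant of $\pi$ with every other label. Finally, $\Z_p^d\cap V_{0,p}=\cO_{K,p}$. We also take $B$ large enough for Theorem~\ref{BT} to apply beyond $Y_0$.

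We need two standard estimates, uniformly in $\gamma$. First, let $F$ be a field of bounded degree with discriminant at most $C^{O(1)}$. Then
\begin{equation}\label{mertens}
\sum_{p\in I}\frac{\#\{\text{degree one primes of $F$ above }p\}}p=(1+o(1))\Lambda .
\end{equation}
Indeed, the sum is $\log\zeta_F(1+1/\log Y_1)+O(\log\log C)$. By the convexity bound near $1$, this value of $\zeta_F$ is the residue times $\log Y_1$, up to an error $C^{o(1)}$. The residue is $C^{o(1)}$, and $\log Y_1\ge C^\eps$.

Second, suppose that for each $p\in I$ we are given a subset of $\F_p^d$ of density $O(1/p)$. For $v\in B_N$, record the primes at which $v$ falls in the subset, together with its residues at those primes. The law of this record is within $O(e^{-\Lambda^2})$, in total variation, of the law given by independent uniform residues. To see this, put $j=\lfloor\Lambda^2\rfloor$. For each record with at most $j$ primes, apply inclusion--exclusion truncated after $j$ further primes. The total error is
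$$\ll e^{O(\Lambda)}O(\Lambda)^j/j!+Y_1^{O(j)}/N,$$
and this also bounds the probability of the larger records. This is the usual Kubilius model. The error is smaller than every power of $1/C$, so we compute with independent residues below.

Let $\zeta(v)\in K$ be the $V_0$-component of $x+v$. Let $\cD(v)$ be the set of primes of $K$ above $I$ that divide $\zeta(v)$. A subset $\mathcal A\subset\cD(v)$ has a class $[\mathcal A]\in\Cl_\gamma$, the image of the product of its primes.

Let $\Omega_\gamma\subset\Cl_\gamma$ be the set of classes of those $t\in T(\mathbb A_f)$ for which there are $\gamma'\in\cG$ and $\varphi\in\mathrm O(V)(\Q)$ with
\begin{equation}\label{omega}
\varphi m\varphi^{-1}=m',\qquad\varphi t(x+\hat\Z^d)=x'+\hat\Z^d .
\end{equation}
Such a $\gamma'$ has the same label as $\gamma$. The group $T(\Q)$ has index at most $4$ in the centralizer of $m$ in $\mathrm O(V)(\Q)$. So each $\gamma'$ gives at most four classes, and $|\Omega_\gamma|\le8R$.

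Finally, consider a label with root $\beta'$ and CM field $K'=\Q(\beta',\sqrt{\beta'^2-4})$. Say that a polynomial $\psi$ is \emph{rich} for this label if, among the degree one primes of $\Q(\beta')$ above $I$, the number $\psi(\beta')$ is divisible by none that is inert in $K'$ and by at least $(1-\eps)\Lambda$ that split in $K'$.

\begin{lemma}\label{typical}
For each $\gamma\in\cG$, at least half of the $v\in B_N$ have the following properties, where $g=\gamma u(v)$.
\begin{enumerate}[\rm(T1)]
\item The pair $(\gamma,v)$ is admissible, and $\prod_{p\notin I\cup S}(1+\ord_p\Delta(g))\le C^\eps$.
\item The primes in $\cD(v)$ have degree one, lie above distinct rational primes, and divide $\zeta(v)$ exactly once. Their number is between $(1-\eps)\Lambda$ and $(1+\eps)\Lambda$.
\item The polynomial $\psi_g$ is rich for at most $C^{O(\eps)}$ labels of $\cG$.
\item At most $C^{O(\eps)}MR/H$ nonempty sets $\mathcal A\subset\cD(v)$ have $[\mathcal A]\in\Omega_\gamma$.
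\end{enumerate}
\end{lemma}

\begin{proof}
Apart from admissibility, we show that the exceptional $v$ have proportion $o(1)$.

\textbf{(T1).} The content of the nonzero polynomial $v\mapsto\Delta(\gamma u(v))$ is at most $C^{O(1)}$. It contributes a factor $C^{o(1)}$, by the divisor bound. By Lemma~\ref{poly}(1), the nonzero values of the primitive part have on average
$$\ll1+\sum_{p\le\sqrt N,\ p\notin I}\frac1p\ll\log\log C$$
prime factors outside $I$, counted with multiplicity. Apply Markov's inequality and $1+j\le2^j$.

\textbf{(T2).} For $p\in I$, the affine map $\zeta:\Z_p^d\to\cO_{K,p}$ is onto. So the first assertion fails with probability
$$\ll\sum_{p\in I}(p^{-2}+p^2/N)=o(1).$$
The second follows from \eqref{mertens} and Chebyshev's inequality.

\textbf{(T3).} Fix a label other than that of $\gamma$. A degree one prime of $\Q(\beta')$ above $p\in I$ corresponds to a root $b\in\F_p$ of this label, and $\pi(b)\ne0$. By \eqref{psi}, this prime divides $\psi_g(\beta')$ exactly when $z=x+v$ lies on the quadric
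$$\bigl(z,(b-\mu)^{-1}z\bigr)=2/c\quad\text{over }\F_p .$$
The form is nondegenerate in $d\ge3$ variables. So the quadric is geometrically irreducible and has density $1/p+O(p^{-2})$. Different roots give different quadrics, which meet in a set of density $O(p^{-2})$.

Let $s_p$ and $i_p$ be the numbers of split and inert degree one primes above $p$. Applying \eqref{mertens} to $K'$ and to $\Q(\beta')$, we see that $\sum2s_p/p$ and $\sum(s_p+i_p)/p$ are both $(1+o(1))\Lambda$.

Give $v$ weight $0$ if one of these inert primes divides $\psi_g(\beta')$. Otherwise give it weight $2^j$, where $j$ of these split primes divide $\psi_g(\beta')$. With independent residues, the mean weight is
$$\prod_{p\in I}\Bigl(1+\frac{s_p-i_p}p+O(p^{-2})\Bigr)=e^{o(\Lambda)}.$$
So $\psi_g$ is rich for this label with probability at most $C^{O(\eps)}/Q$. There are $M\ll Q$ labels, and Markov's inequality gives (T3).

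\textbf{(T4).} Let $\mathcal A$ be a uniformly random subset of $\cD(v)$. Its parts above different $p$ are independent. The part above $p$ is empty with probability at least $1/2$, and is a given singleton $\{\fp\}$ with probability $O(1/p)$. So for $\mathcal B$ containing no prime above $p$,
$$\Pr(\mathcal A=\mathcal B\cup\{\fp\})\ll p^{-1}\Pr(\mathcal A=\mathcal B).$$
Hence the probability that (T2) holds, $\mathcal A\ne\emptyset$ and $[\mathcal A]\in\Omega_\gamma$ is
$$\ll\sum_{\mathcal B}\Pr(\mathcal A=\mathcal B)\sum_{[\fp]\in[\mathcal B]^{-1}\Omega_\gamma}\frac1p\ll\frac{\Lambda R}H .$$
Here $\fp$ runs over degree one primes above $I$, and we used Lemma~\ref{class}, Theorem~\ref{BT} and partial summation. Under (T2) there are at most $2^{(1+\eps)\Lambda}\le C^{O(\eps)}M$ subsets. Markov's inequality gives (T4).
\end{proof}

Both directions of \eqref{choice} were used: (T3) needs $Q\gg M$, while (T4) needs $Q\le C^{O(\eps)}M$.

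\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
It remains to prove part (3). Call a pair $(\gamma,v)$ \emph{typical} if it satisfies (T1)--(T4). There are $\gg MRN^d$ typical pairs. We bound the number with a given characteristic polynomial $\chi$.

By (T2) and \eqref{norm}, the polynomial $\psi$ of a typical pair is rich for the label of that pair. So by (T3), at most $C^{O(\eps)}$ labels occur. Sort the pairs according to $P$ and the lattices $\cL_p$, $p\notin I$. By Lemma~\ref{rigid} and (T1), there are $C^{O(\eps)}$ classes.

Fix $g=\gamma u(v)$ in one class, and let $g'=\gamma'u(v')$ be any member of the same class. Let $h$ and $\varphi$ be as in \eqref{conjugator}, and put $\mathcal M=\varphi^{-1}\Z^d$. For $p\notin I$, the map $h$ preserves $\Z_p^{n+1}$, so $\mathcal M_p=\Z_p^d$.

For $p\in I$, the lattice $\mathcal M_p$ is unimodular and $m$-invariant, and it contains $z=x+v$. By good reduction it splits along $V_0$ and the eigenlines in $V_1$. It agrees with $\Z_p^d$ on $V_1$. On $V_0$ it is a fractional ideal $\fa_p\ni\zeta(v)$ with $\fa_p\bar\fa_p=(1)$. By (T2), these ideals are the localizations of $\prod_{\fp\in\mathcal A}\fp\bar\fp^{-1}$ for some $\mathcal A\subset\cD(v)$.

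Let $t\in T(\mathbb A_f)$ be the corresponding element, equal to $1$ outside $I$. Then $t(x+\hat\Z^d)=z+\mathcal M\otimes\hat\Z$. Since $\varphi z=x'+v'$, condition \eqref{omega} holds. So $[\mathcal A]\in\Omega_\gamma$.

The set $\mathcal A$ determines $\mathcal M$. Hence it determines $\varphi$ up to the finite group of isometries of $\Z^d$. Two members $g',g''$ with the same $\varphi$ are conjugate by $u(a''-a')$. The vector $a''-a'$ is integral at the primes of $I$ by good reduction. It is integral at the other primes because both conjugators preserve $\Z_p^{n+1}$. So $\gamma'$ and $\gamma''$ lie in one double coset. Thus $\gamma'=\gamma''$, $a'=a''$ and $g'=g''$.

By (T4), each class therefore has at most $C^{O(\eps)}(1+MR/H)$ members. Since $MR\ge H$, the number of distinct characteristic polynomials is at least
$$\frac{MRN^d}{C^{O(\eps)}MR/H}=N^dC^{d/2+\eta-O(\eps)}\ge C^{\eta/2}(CN^2)^{d/2}$$
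when $\eps$ is small. By \eqref{count}, we have $\cN_\Gamma(L)\gg C^{\eta/2}e^{dL/2}$ for some $L=\log(CN^2)+O(1)\ll C^{2d}$. As $C$ can be arbitrarily large, (3) holds with any $\kappa<\eta/4d$.
\end{proof}

\section{A corollary}

Theorem~\ref{main} uses only the number of lengths, and none of their algebraic properties. So the criterion is unaffected by bounded errors in the lengths. It also identifies the multiplicities that are special to arithmetic manifolds. Let $\ell_1(\Gamma)<\ell_2(\Gamma)<\cdots$ be the length set.

\begin{corollary}
Let $n\ge4$ and let $\Gamma$ be a nonuniform lattice in $\Isom(\HH^n)$.
\begin{enumerate}
\item If $\{e^{(n-1)\ell_j(\Gamma)/2}\}$ has bounded clustering, then $\Gamma$ is arithmetic.
\item If $\ell_j(\Gamma)\ge\ell_j(\Gamma')-O(1)$ for some nonuniform arithmetic lattice $\Gamma'$ in $\Isom(\HH^n)$, then $\Gamma$ is arithmetic.
\item Suppose that $\Gamma$ is torsion free. The mean multiplicity of the primitive lengths up to $L$ is $\gg e^{(n-1)L/2}/L$ for all large $L$ if and only if $\Gamma$ is arithmetic.
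\end{enumerate}
\end{corollary}

\begin{proof}
The hypothesis of (1) gives square-root growth directly. The hypothesis of (2) gives it by Theorem~\ref{main}(1) for $\Gamma'$.

For (3), let $\cN'(L)$ count the distinct primitive lengths. Then
$$\cN'(L)\le\cN_\Gamma(L)\le\sum_{j\ge1}\cN'(L/j),$$
so $\cN'$ is $O(e^{(n-1)L/2})$ exactly when $\cN_\Gamma$ is. The number of primitive closed geodesics of length at most $L$ is $\asymp e^{(n-1)L}/L$ by \cite{GW}. Apply Theorem~\ref{main}.
\end{proof}

\end{document}
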